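\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\gt}{\tilde{\mathfrak{g}}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Genus Zero Capacities of Projective Manifolds]{The Genus Zero Symplectic Capacities of\\ Projective Manifolds}
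\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the symplectic capacities defined by genus $0$ curves with point and local tangency constraints for every smooth projective variety. They are defined as suprema over all almost complex structures, and we show that the integrable structure attains the supremum. This gives a formula for the McDuff--Siegel capacities in every dimension in terms of free rational curves, and expresses their growth rate through the pseudo-effective threshold.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
A basic use of Gromov--Witten theory is to produce holomorphic curves that survive every change of almost complex structure. The least area at which this can be done, subject to given constraints, is a symplectic capacity. For one point constraint the idea is Gromov's \cite{Gromov}, and for several points it appears in Hutchings \cite{Hutchings}. Local tangency constraints were introduced by Cieliebak--Mohnke \cite{CM18}. They lead to the capacities of Siegel \cite{Siegel} and to the capacities $\gt_k$ of McDuff--Siegel \cite{MS-cap}. The latter were computed in \cite{MS-cap} for four-dimensional convex toric domains, and the question of higher dimensions was raised there. Related lattice formulas were obtained from toric surfaces in \cite{CW}.

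Knowing the Gromov--Witten invariants does not by itself settle the matter. For toric bundles and toric stack bundles, the mirror theorems of \cite{Brown} and \cite{JTY} give all genus $0$ invariants in terms of the base, but rational curves of nonpositive anticanonical degree contribute to them with signs. Wu \cite{Wu} proves that point descendants are positive under hypotheses which exclude or restrict such curves. He also shows that on a $\PP^1$-bundle over projective space the contribution of a free curve can be cancelled exactly.

Our main result, Theorem \ref{main}, computes the genus $0$ capacities of every smooth projective variety $X$, for every K\"ahler form $\omega$ and any number of point and tangency constraints. Informally, it says that no almost complex structure makes the constraints more expensive than the integrable one does when they are in very general position. For a single constraint of contact order $k$, the capacity is
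\[
\min\Big\{\sum_\alpha \omega\cdot C_\alpha \;:\; C_\alpha\subset X \text{ free rational curves},\ \sum_\alpha(-K_X\cdot C_\alpha-1)\geq k\Big\}.
\]
No positivity is assumed of $-K_X$.

The proof has two parts. Theorem \ref{criterion} gives conditions \textbf{(C1)}--\textbf{(C3)} under which an algebraic curve with tangency constraints forces such curves to exist for all almost complex structures. We then verify these conditions for the curves in a collection of least area. Minimizing area to exclude degenerate curves is the idea of Koll\'ar and Ruan (see \cite{Ruan}), and the use of blow-ups to express tangency comes from \cite{Gathmann} and \cite{MS-count}. Two further points arise here. First, a homology class on a blow-up cannot tell one highly tangent branch from several branches of the same curve. We separate the branches by multiplying with a torus of large dimension, a variant of the stabilization used by Hind--Kerman \cite{HK}. Second, cusps satisfy tangency conditions more easily than smooth branches do, and they must be excluded without any ampleness of the normal bundle.

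There are several applications. The formula above computes $\gt_k$ for Zariski open subsets of polarized varieties, and for the smooth loci of singular ones, such as coarse spaces of toric stack bundles (Theorem \ref{open}). Using Xu's theorem on free curves in singular Fano varieties \cite{Xu}, we find the growth rate of the capacities (Theorem \ref{growth}). This extends the stabilized nonsqueezing theorem of \cite{HK} from $\PP^2$ to all rationally connected manifolds of dimension at least $2$ (Corollary \ref{nonsqueezing}). We do not claim that this last obstruction is always sharp, and we prove nothing in higher genus.

Section \ref{sec:prep} recalls what we need about holomorphic curves. The capacities are defined and the results are stated in Section \ref{sec:cap}. Section \ref{sec:criterion} establishes the existence criterion, Section \ref{sec:proof} proves the main theorem, and Section \ref{sec:app} contains the applications.

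All varieties are complex and irreducible. The letter $X$ denotes a smooth projective variety of dimension $n\geq 2$.

\section{Preparatory materials}\label{sec:prep}

\subsection{Gromov--Witten theory}
Let $W$ be a closed manifold with an almost complex structure $J$ tamed by a symplectic form. We use three properties of the primary genus $0$ invariants $\langle\gamma_1,\dots,\gamma_r\rangle^W_{0,r,\beta}$; see \cite{FO}, \cite{LT}.
\begin{description}
\item[(GW1)] They are constant in smooth families of such manifolds.
\item[(GW2)] If one of them is nonzero, then there is a $J$-holomorphic genus $0$ stable map of class $\beta$.
\item[(GW3)] Let $\gamma_j$ be dual to a submanifold $Z_j$. Suppose that only finitely many stable maps of class $\beta$ send the $j$-th marking to $Z_j$ for all $j$, and that each is a simple regular sphere at which the incidence conditions are transverse. Then the invariant is their signed count. The signs are positive if $J$ is integrable and the $Z_j$ are complex.
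\end{description}

Suppose that $J$ is integrable near a point $p$, and let $D=\{f=0\}$ be the germ of a smooth complex hypersurface at $p$. The {\em contact order} of a curve $u$ at $y\in u^{-1}(p)$ is $\ord_y(f\circ u)\in\ZZ_{\geq1}\cup\{\infty\}$. Its behavior in limits follows from the argument principle.

\begin{lemma}[\cite{CM07}, Lemma 7.2]\label{ghost}
Let $(u_l,y_l)$ be pointed genus $0$ curves with contact order at least $t$ at $y_l$, holomorphic for structures equal to $J$ on a fixed neighborhood of $p$. Suppose that they converge in the sense of Gromov. If the limiting marking lies on a nonconstant component, then the contact order there is at least $t$. Otherwise it lies on a maximal tree of constant components, and the contact orders of the adjacent components at their attaching nodes add up to at least $t$.
\end{lemma}
Since the genus is $0$, these nodes lie on distinct nonconstant components.

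\subsection{Preliminaries on rational curves}
We write $c_1(\beta)=-K_X\cdot\beta$. A nonconstant map $u:\PP^1\to X$ is {\em simple} if it is birational onto its image, and {\em free} if $u^*T_X$ is globally generated. A {\em free rational curve} is the image of a simple free map. The following facts are in \cite[II.3, II.7]{Kollar}.
\begin{itemize}
\item Every nonconstant map through a very general point is free.
\item A free map of class $\beta$ has $c_1(\beta)\geq2$, and the space of free maps of class $\beta$ is smooth of dimension $c_1(\beta)+n$.
\item The deformations of a free map cover a dense open set, and a general one avoids any given closed subset of codimension $2$.
\item A map from a tree of rational curves, free or constant on each component, deforms to a free map.
\end{itemize}

A section $v\in H^0(u^*T_X)$ is called {\em tangential} if $v=du(\xi)$ for a rational vector field $\xi$ on $\PP^1$.

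\begin{lemma}\label{tangential}
Consider a family of nonconstant maps $\PP^1\to X$ over a smooth variety $S$. At a general point of $S$, every tangent vector that induces a tangential section is the velocity of a path along which the image curve is constant. In particular, a general simple free map is an immersion.
\end{lemma}
\begin{proof}
Near a general point these vectors form a subbundle of $T_S$. Along an integral curve of a section of this subbundle, the map $(t,s)\mapsto u_s(t)$ has rank at most $1$, so the image is constant.

For simple maps, paths with constant image are reparametrizations. So a general simple free map has a $3$-dimensional space of tangential sections. If $du$ had a zero, this space would have dimension at least $4$.
\end{proof}

\section{Genus zero capacities}\label{sec:cap}

\subsection{Construction}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n\geq4$, and fix $m\geq1$.

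\begin{defn}
A {\em datum} $\dd=(J,p_i,D_i)_{i=1}^m$ consists of
\begin{itemize}
\item distinct points $p_1,\dots,p_m\in M$;
\item an $\omega$-tame almost complex structure $J$, integrable near these points;
\item germs of smooth complex hypersurfaces $D_i=\{f_i=0\}$ at $p_i$.
\end{itemize}
A {\em marked sphere} is a nonconstant $J$-holomorphic map $u:\PP^1\to M$, together with a subset $I\subset\{1,\dots,m\}$ and one point $y_i\in u^{-1}(p_i)$ for each $i\in I$. Its {\em contact vector} has $i$-th entry $\ord_{y_i}(f_i\circ u)$ if $i\in I$, and $0$ otherwise. A {\em collection} is a finite list of marked spheres, with repetitions allowed. Its contact vector, class and area are the sums of those of its members.
\end{defn}

\begin{defn}
For $\bk=(k_1,\dots,k_m)\in\ZZ_{\geq1}^m$, let $a_\bk(\dd)\in(0,\infty]$ be the infimum of the areas of collections with contact vector $\geq\bk$. The {\em genus $0$ capacity} of type $\bk$ is
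\[
g_\bk(M,\omega):=\sup_{\dd}a_\bk(\dd).
\]
For $m=1$ we write $g_k$.
\end{defn}

A $d$-fold cover of a simple sphere can be replaced by $d$ copies of that sphere. This preserves the area and does not decrease the contact vector, so it suffices to use simple spheres. A finite $a_\bk(\dd)$ is attained, because only finitely many classes of bounded area contain $J$-spheres. For $\bk=(1,\dots,1)$ the hypersurfaces play no role, and we are asking for a union of spheres through $m$ points.

The capacity $\gt_k$ of \cite{MS-cap} is defined by the same max-min, with $m=1$, for a Liouville domain with nondegenerate boundary. Here $J$ is an admissible structure on the completion, spheres are replaced by asymptotically cylindrical genus $0$ curves, and area is replaced by the total action of the ends. We allow constant components as in Lemma \ref{ghost}, so the competitors are again finite collections whose contact orders add up to at least $k$. For an arbitrary symplectic manifold, $\gt_k$ is the supremum over embedded Liouville domains. It is therefore monotone under symplectic embeddings of codimension $0$.

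\subsection{Main result}
A datum on $X$ is {\em algebraic} if $J$ is the given complex structure. For fixed $\bk$ only finite jets of the $D_i$ matter, and ``very general'' refers to the irreducible variety of points $p_i$ and such jets. For a closed $2$-form $\omega$ on $X$ put
\[
\rho_k(X,\omega):=\inf\Big\{\sum_\alpha\omega\cdot C_\alpha:\ C_\alpha\text{ free rational curves},\ \sum_\alpha(c_1(C_\alpha)-1)\geq k\Big\}.
\]

\begin{theorem}\label{main}
Let $\omega$ be a K\"ahler form on a smooth projective variety $X$.
\begin{enumerate}
\item For every $\bk$ and a very general algebraic datum $\dd$, we have $g_\bk(X,\omega)=a_\bk(\dd)$.
\item For every $k\geq1$, we have $g_k(X,\omega)=\rho_k(X,\omega)$.
\end{enumerate}
\end{theorem}

For instance, the least area of a union of rational curves through $m$ very general points is a symplectic invariant. If $X$ is Fano and $[\omega]=c_1(X)$, then $X$ has a free rational curve of anticanonical degree $d\geq 2$ exactly when $g_{d-1}(X,\omega)=d$.

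\begin{theorem}\label{open}
\begin{enumerate}
\item Let $\omega$ be a K\"ahler form on $X$ whose class is that of an $\RR$-divisor. Then $\gt_k(U,\omega)=\rho_k(X,\omega)$ for every nonempty Zariski open subset $U\subset X$.
\item Let $Y\subset\PP^e$ be any projective variety of dimension at least $2$, and let $\omega$ be the Fubini--Study form. Let $\pi:X\to Y$ be a resolution obtained by blowing up an ideal supported on the singular locus. Then $\gt_k(U,\omega)=\rho_k(X,\pi^*\omega)$ for every nonempty Zariski open subset $U\subset Y_{\mathrm{reg}}$.
\end{enumerate}
\end{theorem}

By pairing with curves, a K\"ahler form $\omega$ defines an ample class in $N^1(X)_\RR$. Its {\em pseudo-effective threshold} is
\[
\tau(\omega):=\sup\{t:\ \omega+tK_X\text{ is pseudo-effective}\}.
\]

\begin{theorem}\label{growth}
Let $X$ be uniruled and let $\omega$ be a K\"ahler form. If $X$ contains a free rational curve with $c_1\geq3$, then
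\[
\lim_{k\to\infty}\frac{g_k(X,\omega)}{k}=\tau(\omega).
\]
Otherwise a very general point lies on exactly one rational curve, and $g_k(X,\omega)=2k\,\tau(\omega)$ for all $k$.
\end{theorem}

\begin{cor}\label{nonsqueezing}
Suppose that $X$ contains a free rational curve with $c_1\geq 3$; this holds if $X$ is rationally connected. Let $B^2(\lambda)$ be the open disc of area $\lambda$. If $B^2(\lambda)\times\CC^{n-1+N}$ embeds symplectically in $(X,\omega)\times\CC^N$ for some $N\geq0$, then $\lambda\leq\tau(\omega)$.
\end{cor}

\section{Tangency constraints in Gromov--Witten theory}\label{sec:criterion}
In this section we fix $\beta\in H_2(M;\ZZ)$ and $T=(T_1,\dots,T_m)\in\ZZ^m_{\geq1}$, and set
\begin{equation}\label{r}
r:=c_1(\beta)+n-3-\sum_{i=1}^m(n+T_i-2).
\end{equation}

\subsection{Stabilized blow-ups}
Let $A_1,\dots,A_m$ be copies of the $N$-th power of an elliptic curve, and let $A=\prod_iA_i$. Given a datum $\dd$, consider the disjoint submanifolds
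\[
P_i:=\{p_i\}\times\{a\in A:\ a_i=0\}\subset M\times A.
\]
Choose holomorphic coordinates $x_1,\dots,x_n$ at $p_i$ with $D_i=\{x_1=0\}$, and let $x_{n+1},\dots,x_{n+N}$ be linear coordinates on $A_i$. These are normal coordinates along $P_i$.

Blow up $P_i$. Then, $T_i-1$ times, blow up the intersection of the last exceptional divisor with the strict transform of $\{x_1=0\}$. Doing this for all $i$ gives an almost complex manifold
\[
\pi:W\to M\times A
\]
with exceptional prime divisors $E_{i,j}$, $1\leq j\leq T_i$. In the normal coordinates this is the toric modification which inserts the rays $(j,1,\dots,1)$. The toric description shows the following.
\begin{enumerate}
\item[(a)] The discrepancy of $E_{i,j}$ is $j+n+N-2$.
\item[(b)] The ideal $(x_1)+(x_1,\dots,x_{n+N})^{T_i}$ pulls back to $\cO(-F_i)$, where $F_i:=\sum_jjE_{i,j}$. Hence $F_i\cdot\Gamma\leq0$ for every curve $\Gamma$ contracted by $\pi$.
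\item[(c)] There is a chart with coordinates $s,\zeta_1,\zeta_3,\dots,\zeta_{n+N}$, together with those along $P_i$, in which
\[
x_1=s^{T_i}\zeta_1,\qquad x_2=s,\qquad x_l=s\zeta_l\quad(l\geq3).
\]
Its only exceptional divisor is $E_{i,T_i}=\{s=0\}$.
\end{enumerate}

Let $\theta$ be a closed $(1,1)$-form supported near the exceptional locus and positive on the kernel of $d\pi$. For small $\varepsilon>0$, the form $\pi^*(\omega+\omega_A)+\varepsilon\theta$ tames the structure on $W$.

Let $\tilde\beta\in H_2(W;\ZZ)$ be the class over $\beta$ with $E_{i,T_i}\cdot\tilde\beta=1$ and $E_{i,j}\cdot\tilde\beta=0$ for $j<T_i$. By (a), unmarked spheres of class $\tilde\beta$ have complex virtual dimension $r$, whatever $N$ is. If $r\geq0$ and $\gamma\in H^4(M)$, define
\[
\mathcal N_N(\gamma):=\langle\gamma,\dots,\gamma\rangle^W_{0,r,\tilde\beta}.
\]

\begin{lemma}\label{independent}
The number $\mathcal N_N(\gamma)$ does not depend on the datum.
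\end{lemma}
\begin{proof}
Consider germs of smooth charts $(\CC^n,0)\to M$ whose complex structure is tame at the center. Their first jets form a bundle over $M$ with connected fiber, and two charts with the same first jet are joined by linear interpolation. So any two $m$-tuples of such charts with distinct centers are joined by a path. The space of tame structures on a symplectic vector space is contractible. Therefore, after shrinking the charts, the path extends to a path of data with the given endpoints. The corresponding manifolds $W$ form a smooth family, and (GW1) applies.
\end{proof}

\subsection{Separation of branches}
Let $\nu:T_M\to\CC^{mN}$ be a $J$-antilinear bundle map which vanishes on fixed small balls around the $p_i$. Define an almost complex structure on $M\times A$ by
\[
J_\nu(v,b):=(Jv,\ \sqrt{-1}\,b+\nu(v)).
\]
It lifts to $W$, and is tame for small $\nu$. A $J_\nu$-sphere is a pair $(u,a)$, where $u$ is a $J$-sphere and $\bar\partial a$ is a fixed nonzero multiple of $u^*\nu$. Since $H^1(\PP^1,\cO)=0$, every $u$ has such a lift, unique up to translation in $A$. If $u$ is constant, then so is $a$.

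We call $\nu$ {\em separating} if, for every simple $J$-sphere $u$ of area at most $\omega\cdot\beta$, all the components $a_i:\PP^1\to A_i$ of its lift are injective.

\begin{lemma}\label{separate}
Suppose that the simple $J$-spheres of area at most $\omega\cdot\beta$ are covered by countably many smooth families of bounded dimension. Then for every sufficiently large $N$ there are arbitrarily small separating $\nu$.
\end{lemma}
\begin{proof}
Fix such a sphere $u$ and points $y\neq y'$. By the Cauchy--Pompeiu formula, $a(y)-a(y')$ is a nonzero constant times $\int_{\PP^1}u^*\nu\wedge\eta$, where $\eta$ is the meromorphic $1$-form with residues $\pm1$ at $y,y'$.

The map $u$ has an injective immersed point outside the closed balls, and $\eta$ has no zeros. Varying $\nu$ near the image of this point shows that $\nu\mapsto a_i(y)-a_i(y')\in A_i$ is a submersion. Let $2N$ exceed the real dimension of all the families of triples $(u,y,y')$. By Sard's theorem, on each compact piece of such a family the difference is nowhere zero for an open dense set of $\nu$. Baire's theorem finishes the proof.
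\end{proof}

\begin{lemma}\label{project}
Let $\nu$ be separating. Consider a genus $0$ stable map to $(W,J_\nu)$ of class $\tilde\beta$. Suppose that its components not contracted by $\pi$ project to $d_\alpha$-fold covers of simple spheres $u_\alpha$ in $M$. Then the $u_\alpha$ can be marked so that the collection consisting of $d_\alpha$ copies of each $u_\alpha$ has class $\beta$ and contact vector $\geq T$.
\end{lemma}
\begin{proof}
By uniqueness of lifts, the $\alpha$-th component is a $d_\alpha$-fold cover of the strict transform $\Gamma_\alpha$ of a lift $(u_\alpha,a^\alpha)$. Since $a_i^\alpha$ is injective, at most one point of $\PP^1$ is sent to $P_i$ by this lift. If there is one, mark it and let $t_{\alpha,i}$ be its contact order. Otherwise put $t_{\alpha,i}=0$.

By (b), $x_1$ vanishes along $F_i$, so $F_i\cdot\Gamma_\alpha\leq t_{\alpha,i}$. Also by (b), contracted components have nonpositive $F_i$-degree. Hence
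\[
T_i=F_i\cdot\tilde\beta\leq\sum_\alpha d_\alpha t_{\alpha,i}.\qedhere
\]
\end{proof}

\subsection{Existence theorem}
Now let $M=X$ and let $\dd$ be an algebraic datum. Let $\cV_\dd(\beta,T)$ be the moduli scheme of simple maps $u:\PP^1\to X$ of class $\beta$ with points $y_1,\dots,y_m$ such that
\begin{equation}\label{contact}
u(y_i)=p_i,\qquad f_i\circ u\in\mm_{y_i}^{T_i}.
\end{equation}

\begin{theorem}\label{criterion}
Suppose that some algebraic datum $\dd$ satisfies the following conditions.
\begin{description}
\item[(C1)] There is a collection of simple spheres with class $\beta$ and contact vector $\geq T$, and every such collection has exactly one member.
\item[(C2)] A dense open subscheme of $\cV_\dd(\beta,T)$ is smooth of dimension $r$.
\item[(C3)] On a dense open subset of $\cV_\dd(\beta,T)$, every $p_i$ is a smooth point of the image curve.
\end{description}
Then $g_T(X,\omega)\leq\omega\cdot\beta$.
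\end{theorem}
\begin{proof}
By \textbf{(C1)} and \textbf{(C2)} we have $r\geq0$. Let $\cV^\circ$ be the intersection of the open sets in \textbf{(C2)} and \textbf{(C3)}. Embed $X$ in a projective space. Let $Z_1,\dots,Z_r$ be general linear sections of codimension $2$, and let $\gamma$ be their class. They miss the points $p_i$.

Let $\Sigma$ be the scheme of members of $\cV_\dd(\beta,T)$ equipped with further points $z_1,\dots,z_r\in\PP^1$ such that $u(z_j)\in Z_j$. By Kleiman's transversality theorem, $\Sigma$ is finite and reduced, it lies over $\cV^\circ$, and at each of its points all the $y_i,z_j$ are distinct.

Moreover $\Sigma$ is nonempty. Indeed, only finitely many members of $\cV_\dd(\beta,T)$ share an image. So a positive-dimensional subfamily sweeps out a set of dimension at least $2$, and this set meets a general $Z_j$. Each $Z_j$ therefore cuts the dimension by exactly one.

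\emph{Step 1: the points of $\Sigma$ are regular curves in $W$.} Take $\nu=0$, so that $W$ is a complex manifold. For $(u,y_i)\in\cV^\circ$ let $\tilde u$ be the strict transform of $(u,0)$. The point $y_i$ is the only preimage of $p_i$, and $u$ is an immersion there. We may assume that $x_2\circ u$ is a local coordinate at $y_i$. (For $T_i\geq2$ we renumber $x_2,\dots,x_n$. For $T_i=1$ the blow-up does not involve $D_i$, and we may renumber all of $x_1,\dots,x_n$.) Then $\tilde u(y_i)$ lies in the chart (c), $\tilde u$ is transverse to $E_{i,T_i}$, and $\tilde u$ has class $\tilde\beta$.

A deformation of $\tilde u$, over any base, meets $E_{i,T_i}$ along a section $y_i$, and its projection satisfies \eqref{contact}. Its $A$-component is constant on each fiber, and the $A_i$-coordinate vanishes at $y_i$. So the $A$-component is zero. Conversely, \eqref{contact} gives exactly the divisibility needed to lift to the chart (c). Thus the moduli scheme of spheres in $W$ is isomorphic near $\tilde u$ to $\cV^\circ$. Its tangent space has the virtual dimension $r$, so $H^1(\tilde u^*T_W)=0$. The incidence conditions are transverse because $\Sigma$ is reduced.

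The lifts of these finitely many curves, normalized by $a_i(y_i)=0$, depend continuously on $\nu$. For small $\nu$ they remain regular and transverse, with sign $+1$.

\emph{Step 2: $\mathcal N_N(\gamma)>0$ for all large $N$.} Maps of bounded degree to $X$ form a scheme of finite type. So for large $N$, Lemma \ref{separate} gives a small separating $\nu$. Consider a stable map to $(W,J_\nu)$ of class $\tilde\beta$ whose markings go to the $Z_j\times A$.

By Lemma \ref{project} and \textbf{(C1)}, exactly one component is not contracted by $\pi$. It projects to a member of $\cV_\dd(\beta,T)$, and it is the normalized lift of that member. Its image contains the image of the whole curve in $X$, so it meets every $Z_j$. It is therefore one of the curves in Step 1, and it already has class $\tilde\beta$. The remaining components have total class zero, hence are constant. Since the $z_j$ are distinct, stability rules them out. By (GW3),
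\[
\mathcal N_N(\gamma)=\#\Sigma>0.
\]

\emph{Step 3: arbitrary data.} Let $\dd'$ be any datum on $(X,\omega)$, with structure $J'$. No nonconstant sphere is contained in a union of disjoint small balls around the points of $\dd'$. So $J'$ is a limit of structures $J_l$ which equal $J'$ on such balls and for which all simple spheres are regular \cite[Section 3.2]{McS}.

For each $l$, only finitely many classes of area at most $\omega\cdot\beta$ contain $J_l$-spheres. Hence Lemma \ref{separate} applies, with $N$ depending on $l$. By Step 2, Lemma \ref{independent}, (GW2) and Lemma \ref{project}, there is a $J_l$-collection of area $\omega\cdot\beta$ and contact vector $\geq T$. After discarding members we may assume that it has at most $\sum T_i$ of them. Gromov compactness and Lemma \ref{ghost} now give a $J'$-collection of area at most $\omega\cdot\beta$ and contact vector $\geq T$.
\end{proof}

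\section{Proof of the main theorem}\label{sec:proof}
By definition $g_\bk\geq a_\bk(\dd)$. For the reverse inequality we may assume that $a_\bk(\dd)<\infty$. We will check \textbf{(C1)}--\textbf{(C3)} for each member of a suitable collection.

\subsection{Condition {\bf (C1)}: Collections of least area}
Among collections of simple spheres with contact vector $\geq\bk$ and area $a_\bk(\dd)$, choose one with the largest number of members. This is possible because areas of curves are bounded below. Let $\beta_\alpha$ and $t_\alpha$ be the class and contact vector of its $\alpha$-th member, and put
\[
T_{\alpha,i}:=\min(t_{\alpha,i},k_i).
\]
Then $\sum_\alpha T_\alpha\geq\bk$. By minimality of the area, no $T_\alpha$ is zero. When treating the $\alpha$-th member we omit the indices $i$ with $T_{\alpha,i}=0$.

The $\alpha$-th member can be replaced by any collection of simple spheres of class $\beta_\alpha$ and contact vector $\geq T_\alpha$. The result still has contact vector $\geq\bk$ and the same area. By maximality, the replacing collection has one member. This is \textbf{(C1)} for $(\beta_\alpha,T_\alpha)$.

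\subsection{Condition {\bf (C2)}: Smoothness}\label{sec:C2}
We prove \textbf{(C2)} and \textbf{(C3)} for an arbitrary pair $(\beta,T)$ and very general $\dd$. This suffices, as there are only countably many pairs.

Let $\cJ_t$ be the smooth irreducible variety of ideals $(f)+\mm_p^t$, where $p\in X$ and $f\in\mm_p\setminus\mm_p^2$. Put $\cJ=\prod_i\cJ_{T_i}$. Let $\cF$ be the smooth space of parametrized simple free maps of class $\beta$ with distinct points $y_i$. Let $\cV\subset\cF\times\cJ$ be the subscheme defined by \eqref{contact}. Locally it is cut out by $\sum_i(n+T_i-1)$ equations. For very general $\dd$, the quotient of its fiber by $PGL_2$ is $\cV_\dd(\beta,T)$.

A tangent vector to $\cF$ consists of $v\in H^0(u^*T_X)$ and vectors $\eta_i\in T_{y_i}\PP^1$. Let $t_i$ be a coordinate at $y_i$, extend $\eta_i$ to a local vector field, and put $v_i:=v+du(\eta_i)$. A tangent vector to $\cJ_{T_i}$ is represented by a variation $w_i\in T_{p_i}X$ of the point and a variation $h_i\in\cO_{X,p_i}$ of $f_i$, with $df_i(w_i)+h_i(p_i)=0$. The linearization of \eqref{contact} is
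\begin{equation}\label{linear}
v_i(y_i)=w_i,\qquad df_i(v_i)+h_i\circ u\equiv0\mod t_i^{T_i}.
\end{equation}
So $\cV\to\cJ$ is smooth of relative dimension $r+3$ wherever the map
\begin{align*}
L:T\cF&\to\bigoplus_i\big\{(w,\phi)\in T_{p_i}X\oplus\CC[t_i]/(t_i^{T_i}):\ df_i(w)=\phi(0)\big\},\\
(v,\eta_i)&\mapsto\big(v_i(y_i),\ df_i(v_i)\big)_i
\end{align*}
is surjective.

\begin{lemma}\label{smooth}
Let $\cV_0$ be an irreducible component of $\cV$ that dominates $\cJ$. Then $\cV\to\cJ$ is smooth of relative dimension $r+3$ at a general point of $\cV_0$.
\end{lemma}
\begin{proof}
Give $\cV_0$ its reduced structure. We work on the dense open subset which is smooth, meets no other component, and is submersive over $\cJ$. It is enough to find one point of it at which $L$ is surjective.

Taking $h_i=0$ in \eqref{linear} shows that the image of $L$ contains $\bigoplus_i T_{p_i}D_i\oplus 0$. So it remains to show that the jets $df_i(v_i)$ can be prescribed arbitrarily.

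Let $\cT\subset u^*T_X$ be the subsheaf of sections $v$ such that, at each $y_i$, we have $df_i(v+du(\eta_i))\equiv0$ mod $t_i^{T_i}$ for some $\eta_i$. The required surjectivity is that of $H^0(u^*T_X)\to H^0(u^*T_X/\cT)$. It holds if $H^1(\cT)=0$, hence if $\cT$ is generically generated by global sections.

Choose the representative $D_1$ of the first jet so that it does not contain the branch of $u$ at $y_1$. Let $S$ be a small neighborhood of $p_1$ in $D_1$. Map $S$ to $\cJ$ by sending $b$ to the jet of $D_1$ at $b$, with the other jets fixed, and lift this map to $\cV_0$. We obtain
\[
\Phi:\PP^1\times S\to X,\qquad \Phi(y_1(b),b)=b.
\]
In a coordinate $t$ centered at $y_1(b)$, write $f_1\circ\Phi=t^e\psi(t,b)$, where $e\geq1$ and $\psi(0,b)\not\equiv0$. At a point $b$ with $\psi(0,b)\neq0$, the Jacobian of $\Phi$ is a unit times $t^{e-1}$. For such $b$, the map
\[
d\Phi:T_{\PP^1}\oplus(T_bS\otimes\cO)\to u_b^*T_X
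\]
is generically surjective. Its source is globally generated, and its image lies in $\cT$ by \eqref{linear}. So $L$ is surjective at the point of $\cV_0$ over $b$.
\end{proof}

A general fiber of $\cV\to\cJ$ meets only the dominating components, and it meets any given dense open subset of them in a dense subset. So Lemma \ref{smooth} proves \textbf{(C2)}.

\subsection{Condition {\bf (C3)}: Absence of cusps}

\begin{lemma}\label{cusp}
A general member of a dominating component $\cV_0$ is an immersion at every $y_i$.
\end{lemma}
\begin{proof}
Suppose that the branch at $y_1$ of a general member has multiplicity $\mu\geq2$. Fix a general member, and let $t$ be an affine coordinate on $\PP^1$ centered at $y_1$. By Lemma \ref{smooth}, every solution of \eqref{linear} is tangent to the reduced variety $\cV_0$. We construct a solution that cannot be.

Let $\Xi$ be the $\mu$-dimensional space of rational vector fields spanned by $t^{1-j}\partial_t$, $1\leq j\leq\mu$. Since $du$ vanishes to order $\mu-1$ at $y_1$, the section $du(\xi)$ is regular for $\xi\in\Xi$. The class of $df_1(du(\xi))=\xi(f_1\circ u)$ lies in
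\[
Q:=(t^{\max(T_1-\mu,0)})/(t^{T_1}),\qquad \dim Q\leq\mu.
\]
Let $x\in\cO_{X,p_1}$ have order $\mu$ on the branch. Some multiple $l\mu$ with $l\geq0$ lies between $T_1-\mu$ and $T_1-1$, so $x^l\circ u$ is a nonzero element of $Q$. The quotient of $Q$ by this element has dimension less than $\mu$. Hence there are $0\neq\xi\in\Xi$ and $h_1\in\CC x^l$ with
\[
df_1(du(\xi))+h_1\circ u\equiv0\mod t^{T_1}.
\]
Put $v=du(\xi)$, $\eta_1=0$ and $w_1=v(y_1)$. For $i\neq1$ put $\eta_i=-\xi$, $w_i=0$ and $h_i=0$. This solves \eqref{linear}.

The multiplicity at $y_1$ is $\mu$ for all nearby members. So in local coordinates $v=w_1+O(t^\mu)$. On the other hand $v$ has order $\mu-j<\mu$, where $t^{1-j}\partial_t$ is the most singular term of $\xi$. It follows that $w_1\neq0$.

But $v$ is tangential. By Lemma \ref{tangential}, our vector is the velocity of a path in $\cV_0$ along which the image curve is constant. Along this path $p_1$ stays in the finite singular set of that curve. So $w_1=0$, a contradiction.
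\end{proof}

Over the open subset of $\cF$ where $u$ is an immersion at the $y_i$, the projection $\cV\to\cF$ is smooth, since the $h_i\circ u$ in \eqref{linear} are then arbitrary. A general point of $\cF$ has its markings at smooth points of the image curve. Together with Lemma \ref{cusp} this proves \textbf{(C3)}.

Theorem \ref{criterion} now applies to every $(\beta_\alpha,T_\alpha)$. For any datum it gives collections of area at most $\omega\cdot\beta_\alpha$ and contact vector $\geq T_\alpha$. Their union shows that
\[
g_\bk(X,\omega)\leq\sum_\alpha\omega\cdot\beta_\alpha=a_\bk(\dd).
\]
This proves part (1) of Theorem \ref{main}.

\subsection{One constraint}
Let $m=1$, so that $r=c_1(\beta)-1-T$. Part (2) of Theorem \ref{main} follows from part (1) and the next lemma, applied with $T\leq k$.

\begin{lemma}\label{one}
For very general $\dd$, the scheme $\cV_\dd(\beta,T)$ is nonempty if and only if $\beta$ is the class of a free rational curve and $T\leq c_1(\beta)-1$.
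\end{lemma}
\begin{proof}
If it is nonempty, then its members are free, and $r\geq0$ by \textbf{(C2)}.

Conversely, let $u$ be a general simple free map of class $\beta$. It is an immersion by Lemma \ref{tangential}. Its normal bundle is $\bigoplus_{j=1}^{n-1}\cO(e_j)$, with $e_j\geq0$ and $\sum e_j=c_1(\beta)-2$. Choose $y\in\PP^1$ and an affine coordinate $t$ centered at $y$. Choose analytic coordinates on $X$ in which $u(t)=(0,\dots,0,t)$ and $\partial/\partial x_j$ is the standard frame of $\cO(e_j)$ over the $t$-line. Put
\[
f:=\sum_{j=1}^{n-1}x_n^{\,e_1+\dots+e_{j-1}}x_j.
\]
This defines a smooth hypersurface containing the branch.

The normal sections $t^l\,\partial/\partial x_j$, $1\leq l\leq e_j$, lift to global sections of $u^*T_X$ vanishing at $y$. The form $df$ sends them to $t,t^2,\dots,t^{c_1(\beta)-2}$. Since $u$ is free, $v(y)$ can also be prescribed. So $L$ is surjective at this point whenever $T\leq c_1(\beta)-1$, and $\cV\to\cJ$ is dominant.
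\end{proof}

\section{Applications}\label{sec:app}

\subsection{The McDuff--Siegel capacities}
For every closed symplectic manifold $M$,
\begin{equation}\label{stretch}
\gt_k(M)\leq g_k(M).
\end{equation}
This is the neck-stretching argument used in \cite{MS-cap}. Let $V\subset M$ be a Liouville domain with nondegenerate boundary, with a given admissible structure and local hypersurface. Stretch the neck along $\partial V$. For each neck length there is a collection of at most $k$ spheres with contact at least $k$ and area at most $g_k(M)$. By SFT compactness \cite{BEHWZ} and Lemma \ref{ghost}, the limit contains curves in the completion of $V$ with total contact at least $k$. Their total action is at most $g_k(M)$, because the other components have nonnegative area.

\begin{proof}[Proof of Theorem \ref{open}]
\emph{Upper bounds.} In case (1), use monotonicity, \eqref{stretch} and Theorem \ref{main}.

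In case (2), let $E$ be the effective exceptional divisor of the blow-up, and let $V\subset U$ be a Liouville domain. Choose a closed $(1,1)$-form $\theta$ in the class $-E$ such that $\pi^*\omega+\varepsilon\theta$ is K\"ahler for small $\varepsilon>0$. Off $E$ we have $\theta=dd^c\psi$. Replace $\theta$ by $\theta-dd^c(\chi\psi)$, where $\chi=1$ near $V$ and $\chi$ has compact support in $X\setminus E$. For small $\varepsilon$ the form $\pi^*\omega+\varepsilon\theta$ is still K\"ahler, and it equals $\omega$ on $V$. Free curves have nonnegative $E$-degree, so
\[
\gt_k(V)\leq\rho_k(X,\pi^*\omega+\varepsilon\theta)\leq\rho_k(X,\pi^*\omega).
\]

\emph{Lower bounds.} In both cases, after shrinking $U$, its complement in $X$ or in $Y$ is the support of an effective $\RR$-Cartier divisor in the class $[\omega]$. Then $\omega|_U=dd^c\varphi$ for an exhausting function $\varphi$. Fix a very general algebraic datum with $p\in U$.

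Choose regular values $c_l\to\infty$ of $\varphi$. Let $V_l$ be a small perturbation of $\{\varphi\leq c_l\}$ with nondegenerate boundary. Choose an admissible structure on its completion which equals the complex structure of $U$ on $U_l:=\{\varphi<c_l-1\}$.

Suppose that $\gt_k(U)<a$. For every large $l$ there are at most $k$ punctured spheres in the completion with total contact at least $k$ and total action less than $a$. Their parts over $U_l$ are proper holomorphic curves of genus $0$, and have total area less than $a$ by Stokes' theorem.

We apply exhaustive Gromov compactness \cite{FH}. It says that proper marked curves in the sets of an exhaustion, with bounded area, genus and number of markings, subconverge over every compact set to a proper nodal curve. With Lemma \ref{ghost}, this gives finitely many proper nonconstant holomorphic maps $\Sigma_\alpha\to U$ from connected planar surfaces, each with one marked point. Their total contact is at least $k$ and their total area is at most $a$.

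The image of $\Sigma_\alpha$ is a closed analytic curve in $U$ of finite area. Its closure is algebraic by the theorems of Bishop \cite{Bishop} and Chow. So $\Sigma_\alpha$ is a finite branched cover of a punctured compact Riemann surface. Being planar, it has finitely many branch points by the Riemann--Hurwitz formula, so it is a punctured sphere. The map therefore extends to $\PP^1\to X$.

Pass to simple spheres and apply Lemma \ref{one}. We get free rational curves on $X$ with $\sum(c_1(C_\alpha)-1)\geq k$ and total area at most $a$. Hence $\rho_k\leq a$.
\end{proof}

\subsection{Growth of the capacities}

\begin{lemma}\label{slope}
If $X$ is uniruled, then $\tau(\omega)=\inf_C\,\omega\cdot C/c_1(C)$, where $C$ runs over the free rational curves.
\end{lemma}
\begin{proof}
Free curves pair nonnegatively with pseudo-effective classes, so $\tau(\omega)$ is at most the infimum. For the reverse inequality, approximate $\omega$ by ample rational classes $H$ with $H-\omega$ nef. Since $\tau$ is continuous on the ample cone, it suffices to find a free curve with $(H+\tau(H)K_X)\cdot C=0$.

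By \cite[Corollary 1.3.3]{BCHM}, the $K_X$-minimal model program with scaling of $H$ gives a birational contraction $X\dashrightarrow X'$ and a Mori fiber space $X'\to Z$. The transform of $H+\tau(H)K_X$ is numerically trivial on its fibers. A general fiber is a terminal Fano variety.

Xu \cite[Theorem 1.1]{Xu} proves that every klt Fano variety has a free rational curve in its smooth locus. Such a curve in a general fiber is free in $X'_{\mathrm{reg}}$. The inverse map $X'\dashrightarrow X$ is an open embedding outside a subset of codimension $2$, and a general deformation of the curve avoids this subset. This deformation is the required curve in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
By Theorem \ref{main} and Lemma \ref{slope}, $g_k\geq(k+1)\tau(\omega)$.

Let $C'$ be a free rational curve with $c_1(C')\geq3$, and let $C$ be any free rational curve. Deform both to pass through a very general point. The curve $C'$ still moves with this point fixed, so we may assume that $C'\neq C$. Join $C'$ and $s$ copies of $C$ into a tree, and smooth it. The cycle $C'+sC$ has a component of multiplicity one, so the smoothing is simple. Using copies of this curve in Theorem \ref{main} gives
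\[
\limsup_{k\to\infty}\frac{g_k}{k}\leq\frac{\omega\cdot(C'+sC)}{c_1(C'+sC)-1}.
\]
Let $s\to\infty$ and apply Lemma \ref{slope}.

Now suppose that every free rational curve has $c_1=2$. Two distinct rational curves through a very general point would smooth to one with $c_1=4$, so there is only one. Theorem \ref{main} and Lemma \ref{slope} give $g_k=k\min_C\omega\cdot C=2k\,\tau(\omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonsqueezing}]
Fix $\lambda'<\lambda$, an integer $k$, and $R>k\lambda'$. The open polydisc with areas $\lambda',R,\dots,R$ embeds in $X\times A$, where $A$ is a product of $N$ elliptic curves of large area.

This polydisc is symplectomorphic to the Zariski open subset $\CC^{n+N}$ of a product of projective lines with the same areas. The only rational curves of area less than $R$ in that product are the lines of area $\lambda'$. By Theorem \ref{open}, the polydisc has $\gt_k=k\lambda'$. By \eqref{stretch} and Theorem \ref{main},
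\[
k\lambda'\leq g_k(X\times A)=g_k(X).
\]
Divide by $k$ and apply Theorem \ref{growth}.
\end{proof}

\begin{example}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree $d\leq n-1$, and let lines have area $1$. A general point lies on infinitely many free lines, and smoothing unions of them gives free rational curves of all degrees. For every nonempty Zariski open $U\subset X$ we obtain
\[
\gt_k(U)=\Big\lceil\frac{k+1}{n+2-d}\Big\rceil.
\]
\end{example}

\subsection{Toric bundles}
Let $\pi:\cP\to B$ be a toric bundle over a smooth projective base, associated with a principal torus bundle, with smooth projective fiber. Let $\mathbf r_j$ be the primitive ray generators of the fan, and let $U_j$ be the corresponding invariant divisors of $\cP$. Then $-K_\cP=-\pi^*K_B+\sum_jU_j$.

Call a nonzero class $\cD\in H_2(\cP;\ZZ)$ {\em admissible} if $U_j\cdot\cD\geq0$ for all $j$, and $\pi_*\cD$ is zero or is the class of a free map to $B$. These inequalities select exactly the hypergeometric factors in the non-equivariant $I$-function of \cite{Brown}, \cite{JTY} that have a nonzero component in $H^0(\cP)$.

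\begin{prop}\label{toric}
A class $\cD$ is the class of a free rational curve if and only if it is admissible and is of neither of the following types:
\begin{enumerate}
\item $\pi_*\cD=0$, and $\cD=d\,\cD_0$ with $d\geq2$ and $c_1(\cD_0)=2$;
\item $U_j\cdot\cD=0$ for all $j$, and $\pi_*\cD$ is not the class of a free rational curve in $B$.
\end{enumerate}
\end{prop}
\begin{proof}
The class of a free map is admissible, since the map can be moved to pass through a very general point.

Conversely, let $\cD$ be admissible. Choose $b:\PP^1\to B$ of class $\pi_*\cD$ through a very general point, and disjoint reduced divisors $\Delta_j\subset\PP^1$ of degrees $U_j\cdot\cD$. For each character $\chi$, the class $\sum_j\langle\chi,\mathbf r_j\rangle U_j$ is pulled back from the line bundle on $B$ associated with $\chi$. So the degrees match, and the torus bundle pulled back by $b$ has a rational section with divisor $\sum_j\mathbf r_j\Delta_j$. This section extends to a lift $\PP^1\to\cP$ with $U_j$-degrees $U_j\cdot\cD$. A class in $H_2(\cP;\ZZ)$ is determined by these degrees and its image in $B$, so the lift has class $\cD$. A torus translate of it passes through a very general point, and is therefore free.

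Suppose that a general deformation of this map is a $d$-fold cover, $d\geq2$, of a curve $C$. Counting dimensions gives $d\,c_1(C)\leq c_1(C)+2d-2$, so $c_1(C)=2$. The formula for $K_\cP$ then shows that either $C$ lies in a fiber or all $U_j\cdot C$ vanish.

If $\cD$ is as in (1), its $U_j$-degrees are supported on two opposite rays. Every free map of class $\cD$ then covers the closure of an orbit of a one-parameter subgroup, with degree $d$. If all $U_j\cdot\cD$ vanish, the torus bundle is trivial on the normalization of the image of $b$, and lifts of $b$ are constant sections. Such a lift is simple exactly when $b$ is.
\end{proof}

Theorem \ref{main} and Proposition \ref{toric} reduce $g_k(\cP)$ to a minimization over the free curves of the base and the lattice points of the fiber. The coarse space of a projective toric stack bundle is resolved by a toric bundle over the same base, so Theorem \ref{open}(2) does the same for the capacities $\gt_k$ of its smooth locus.

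\end{document}
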